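\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\RR{\mathbb{R}}
\renewcommand{\H}{{\mathcal H}}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\M}{\mathcal M}
\newcommand{\E}{\boldsymbol E}
\newcommand{\F}{\boldsymbol F}
\newcommand{\K}{\boldsymbol K}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\be}{\boldsymbol e}
\newcommand{\pmax}{p_{\mathrm{max}}}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Minimal planar clusters with comparable areas\\ are connected}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove the planar soap bubble conjecture for any number of equal areas:
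  in a cluster of least perimeter every region is connected. The same holds
  whenever the largest area is at most $3+2\sqrt2$ times the smallest one.
  The proof rests on an exact duality between minimal clusters and a packing
  problem.
\end{abstract}

\section{Introduction}\label{sec:introduction}

A minimal cluster is a shortest network of curves which bounds $N$ disjoint
regions of $\RR^2$ with given areas $a_1,\dots,a_N$. Minimal clusters exist and
consist of finitely many circular arcs meeting in threes (Almgren~\cite{A},
Morgan~\cite{M}). The existence theory allows a region to be made of several
pieces. The \emph{soap bubble conjecture} (Conjecture~\ref{conj:soap}, see
Heppes' problem in \cite[Problem~5]{SM}) asserts that this never happens in a
minimizer.

For $N=2$ the conjecture follows from the double bubble theorem of Foisy et
al.~\cite{FABHZ}, and for $N=3$ from the triple bubble theorem of
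Wichiramala~\cite{W}. Paolini and Tamagnini~\cite{PT} proved it for four equal
areas, and Paolini and Tortorelli~\cite{PTo} then identified the minimizer. In
$\RR^n$, Milman and Neeman~\cite{MN} proved connectedness for $N\le n$. Recent
preprints \cite{Wa,C1,C2} show that the minimizers are the standard bubbles for
all $N\le n+1$, which in the plane means $N\le3$.

For a large number of equal areas, Hales' honeycomb theorem~\cite{H} determines
the perimeter to leading order (see also~\cite{HM}), and Caroccia, DeMason and
Maggi~\cite{CDM} show that most regions of a low-energy cluster resemble regular
hexagons. Such estimates have errors which grow with $N$, so they cannot rule
out a single disconnected region. The bound of \cite[Theorem~3.4]{PT} allows
each region a number of components of order $N^4$.

In this paper we treat all values of $N$ at once. In
Theorem~\ref{thm:connected} we prove that \emph{every region of a minimal
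cluster is connected, provided that}
\[
  \max_i a_i\le (3+2\sqrt2)\min_i a_i ,\qquad 3+2\sqrt2=5.828\dots
\]
In particular the conjecture is true for $N$ equal areas, for every $N$. For
arbitrary areas, with $\alpha=\min_j a_j$, we prove that each region with
$a_i\le(3+2\sqrt2)\alpha$ is connected and that each of the other regions has
fewer than $(a_i+\alpha)^2/(4\alpha a_i)$ components
(Theorem~\ref{thm:components}). The conjecture remains open for these larger
regions.

Our main tool is a dual formula for the least perimeter $p(\ba)$, valid for all
$N$ and all areas (Theorem~\ref{thm:duality}):
\begin{equation}\label{eq:intro}
  p(\ba)=2\min\Bigg\{\sqrt{w\sum_{i=1}^N a_i}-\sum_{i=1}^N\sqrt{k_ia_i}\Bigg\}.
\end{equation}
The minimum is over all families of sets $K_1,\dots,K_N$, of any areas
$k_1,\dots,k_N$, lying in a container of any shape and area $w$, at distance at
least $1$ from each other and from the boundary of the container. An optimal
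family is obtained by dilating and translating the components of a minimal
cluster. The dilation factor is $\lambda-p_i$, where $p_i$ is the pressure and
$\lambda$ is any number larger than all the pressures.

The dual problem has no area constraints, so pieces can be handed from one set
to another. When $\lambda$ decreases to the highest pressure $p_h$, the set
$K_h$ loses all its area. If now some $K_i$ has two pieces of positive area, and
$a_i$ is comparable to $a_h$, giving the smaller piece to $K_h$ increases
$\sum_j\sqrt{k_ja_j}$, against minimality. This is the idea of the proof. It
needs no enumeration of topologies and no numerical estimates.

Several ingredients come from earlier work. The translations above form the
reciprocal figure of a foam, found by Moukarzel~\cite{Mo}; related objects are
the quasi-centers of \cite{MN} and the dual Airy functions of \cite{CBS}. One
half of~\eqref{eq:intro} adapts Gromov's proof of the isoperimetric
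inequality~\cite{G}, in the version with the Brenier map (see~\cite{FMP}). Here
we keep the jump part of the derivative of the map and use it to bound a
perimeter from \emph{above}. Our separation condition is the reverse of the
condition on paired calibrations~\cite{LM}. Optimal transport to finitely many
points is used for clusters in~\cite{Wa}, and concavity properties of the least
perimeter were used to control components by Hutchings~\cite{Hu}.

Section~\ref{sec:notation} contains the definitions and the results we quote. In
Section~\ref{sec:transport} we construct a cluster from a packing, and in
Section~\ref{sec:packing} a packing from a cluster. In
Section~\ref{sec:estimates} we deduce the estimates on $p$ which are applied in
Section~\ref{sec:connected} to prove connectedness.

\section{Notation and preliminary results}\label{sec:notation}

We mostly follow the notation of \cite{PT}. We write $m$ for the Lebesgue
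measure, $B_R$ for the open disk of radius $R$ centered at the origin, and
$\RR_+=(0,\infty)$. An \emph{$N$-cluster} is a family $\E=(E_1,\dots,E_N)$ of
sets with finite area and finite perimeter which are disjoint up to null sets.
Its \emph{regions} are these sets and the \emph{external region}
$E_0=\RR^2\setminus\bigcup_{i\ge1}E_i$. We put
$\boldsymbol m(\E)=(m(E_1),\dots,m(E_N))$ and
\begin{equation}\label{eq:perimeter}
  P(\E)=\frac12\sum_{i=0}^N P(E_i)
  =\H^1\Bigg(\bigcup_{0\le i<j\le N}\partial^*E_i\cap\partial^*E_j\Bigg),
\end{equation}
where $\partial^*$ is the reduced boundary (see \cite[Chapter~29]{FM}). For
$\ba\in\RR_+^N$ let
\[
  p(\ba)=\inf\{P(\E)\colon \boldsymbol m(\E)=\ba\},
\]
and let $\M(\ba)$ be the set of clusters attaining the infimum. The function $p$
is symmetric. If some entries of a vector are zero, $p$ is evaluated after
deleting them, and $p(\boldsymbol 0)=0$.

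\begin{definition}[stationary cluster]\label{def:stationary}
  A cluster $\E$ is \emph{stationary} if $E_1,\dots,E_N$ are bounded, have
  positive area and, after a modification on null sets:
  \begin{enumerate}
  \item $\partial\E=\bigcup_i\partial E_i$ is a finite union of segments,
    circular arcs or circles, called \emph{edges}, each of which separates two
    different regions;
  \item edges meet only at their end-points, called \emph{vertices}, and at each
    vertex exactly three edges meet, with angles of 120 degrees;
  \item there are real numbers $p_0=0,p_1,\dots,p_N$, the \emph{pressures}, such
    that an edge between $E_i$ and $E_j$ has curvature $|p_i-p_j|$ and, if it is
    not straight, has its center on the side of the higher pressure.
  \end{enumerate}
  We put $\pmax=\max\{p_1,\dots,p_N\}$.
\end{definition}

The connected components of $\RR^2\setminus\partial\E$ are called the
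\emph{faces} of $\E$. Each face $C$ belongs to one region, whose pressure we also
denote by $p_C$. A region is \emph{connected} if it has only one face, and the
cluster is \emph{connected} if $E_1,\dots,E_N$ are. A bounded face of $E_0$ is an
\emph{empty chamber}.

We will often \emph{split off} a face, that is, declare a face of a disconnected
region $E_i$ ($i\ge1$), or an empty chamber, to be a new region. The result is a
stationary $(N+1)$-cluster with the same perimeter, in which every face keeps its
pressure.

\begin{theorem}[existence and regularity]\label{thm:existence}\cite{M,FM}
  For every $\ba\in\RR_+^N$ the set $\M(\ba)$ is not empty, and all its elements
  are stationary.
\end{theorem}

A \emph{weak minimizer} is a cluster of least perimeter among those with
$m(E_i)\ge a_i$ for all $i\ge1$. We denote the set of weak minimizers by
$\M^*(\ba)$. They appear only in Theorem~\ref{thm:weak}.

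\begin{proposition}[weak minimizers]\label{prop:weak}\cite{M,W}
  The set $\M^*(\ba)$ is not empty. If $\E\in\M^*(\ba)$, then $\E$ is
  stationary, $E_0$ is connected, and $p_i=0$ whenever $m(E_i)>a_i$.
\end{proposition}

\begin{theorem}[gradients of convex functions]\label{thm:BV}
  \cite[Section~6.3]{EG}, \cite[Theorem~3.78]{AFP}
  Let $u\colon B_R\to\RR$ be convex and let $T=\nabla u$. Then
  $T\in BV_{\mathrm{loc}}(B_R;\RR^2)$, and $DT$ is a measure with values in the
  symmetric positive semidefinite matrices. Moreover $\H^1$-almost every point at
  which $T$ has no approximate limit belongs to the jump set $J_T$, where $T$ has
  approximate limits $T^+\neq T^-$ on the two sides of a line with unit normal
  $\nu$. The restriction of $DT$ to $J_T$ is $(T^+-T^-)\otimes\nu\,\H^1$.
\end{theorem}

We denote by $\Delta u$ the trace of $DT$, which is a nonnegative measure, and by
$\nabla^2u$ the density of the absolutely continuous part of $DT$.

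\begin{theorem}[Brenier map]\label{thm:brenier}\cite{Br,Mc}
  Let $g\ge0$ be a bounded Borel function with compact support in $\RR^2$ and
  with $\int g=m(B_R)$. There is a convex function $u\colon B_R\to\RR$ such that
  $T=\nabla u$ satisfies $m(T^{-1}(A))=\int_A g$ for every Borel set $A$, and
  \[
    g(T(x))\det\nabla^2u(x)=1\qquad\text{for almost every }x\in B_R.
  \]
\end{theorem}

\begin{conjecture}[soap bubble conjecture]\label{conj:soap}\cite{SM}
  Every minimal cluster is connected.
\end{conjecture}

\section{From packings to clusters}\label{sec:transport}

\begin{definition}[packing]
  An \emph{$N$-packing} is a family $\K=(K_0,K_1,\dots,K_N)$ of closed subsets of
  $\RR^2$ with positive measure, such that $\RR^2\setminus K_0$ is bounded and
  \[
    \dist(K_i,K_j)\ge1\qquad\text{for }0\le i<j\le N.
  \]
  We write $w=m(\RR^2\setminus K_0)$ and $k_i=m(K_i)$ for $i=1,\dots,N$.
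\end{definition}

\begin{proposition}[upper bound]\label{prop:transport}
  For every $N$-packing $\K$, every $\bb\in[0,\infty)^N$ and every $\lambda>0$,
  \begin{equation}\label{eq:transport}
    p(\bb)\le \frac w\lambda+\lambda\sum_{i=1}^N b_i-2\sum_{i=1}^N\sqrt{k_ib_i}.
  \end{equation}
\end{proposition}

\begin{proof}
  If $b_i=0$ we can drop $K_i$ from the packing without changing $w$. So we
  suppose that $N\ge1$ and that all the $b_i$ are positive. Let
  $V=\sum_{i=1}^Nb_i$ and fix $\rho$ such that
  $\RR^2\setminus K_0\subseteq B_\rho$. For $R$ large put
  \[
    b_0=\pi R^2-V,\qquad
    k_0=m(K_0\cap B_{\lambda R})=\lambda^2\pi R^2-w,
  \]
  \[
    g=\frac{b_0}{k_0}\,1_{K_0\cap B_{\lambda R}}
      +\sum_{i=1}^N\frac{b_i}{k_i}\,1_{K_i}.
  \]
  Then $\int g=\pi R^2$. Let $T=\nabla u$ be given by Theorem~\ref{thm:brenier}.
  For $i\ge1$ let $F_i$ be the set of points $x\in B_R$ where $u$ is
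  differentiable and $T(x)\in K_i$, and let
  $F_0=\RR^2\setminus\bigcup_{i\ge1}F_i$. For $i=0,\dots,N$ we have
  $m(F_i\cap B_R)=b_i$ and
  \begin{equation}\label{eq:MA}
    |T|\le\lambda R,\qquad T\in K_i,\qquad \det\nabla^2u=\frac{k_i}{b_i}
    \qquad\text{a.e.\ in }F_i\cap B_R.
  \end{equation}
  Our competitor is $\F=(F_1,\dots,F_N)$.

  \emph{Step 1:} we claim that $F_1,\dots,F_N\subseteq B_{R-1}$ if $R$ is large.
  Suppose that $x\in F_i$, with $i\ge1$ and $|x|\ge R-1$. Let $e=x/|x|$ and
  $\theta=1/20$, and consider the cone
  \[
    \Gamma=\{T(x)+z\colon z\cdot e>|z|\cos\theta\}.
  \]
  Since $|T(x)|<\rho$, the points of $\Gamma$ with $2\rho<|z|<\lambda R-\rho$ lie
  in $K_0\cap B_{\lambda R}$. Therefore
  \begin{equation}\label{eq:cone1}
    m(T^{-1}(\Gamma))\ge\frac{b_0}{k_0}\,\theta\big((\lambda R-\rho)^2-4\rho^2\big)
    =(\theta+o(1))R^2\qquad\text{as }R\to\infty.
  \end{equation}
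  On the other hand let $T(y)\in\Gamma$ and $d=|y-x|$. By convexity
  $(T(y)-T(x))\cdot(y-x)\ge0$, so the angle between $y-x$ and $e$ is at most
  $\pi/2+\theta$. Hence
  \[
    R^2>|y|^2=|x|^2+2|x|\,e\cdot(y-x)+d^2\ge R^2-2R-2R\theta d+d^2,
  \]
  which gives $d\le2R\theta+\sqrt{2R}$. So
  \begin{equation}\label{eq:cone2}
    m(T^{-1}(\Gamma))\le\pi\big(2R\theta+\sqrt{2R}\big)^2=(4\pi\theta^2+o(1))R^2.
  \end{equation}
  The bounds \eqref{eq:cone1} and \eqref{eq:cone2} do not depend on $x$, and they
  are incompatible for large $R$ because $4\pi\theta<1$. The claim is proved.

  \emph{Step 2:} we claim that $\F$ is a cluster and that
  \begin{equation}\label{eq:jump}
    P(\F)\le\Delta u(\Sigma),\qquad\text{where }
    \Sigma=\bigcup_{0\le i<j\le N}\partial^*F_i\cap\partial^*F_j.
  \end{equation}
  Almost everywhere in $B_R$, the characteristic function of $F_i$ is the
  composition of $T$ with the Lipschitz function $\max\{0,1-\dist(\cdot,K_i)\}$.
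  Hence it belongs to $BV_{\mathrm{loc}}(B_R)$. By Step~1 the sets $F_i$ have
  finite perimeter in $\RR^2$, and $\Sigma\subseteq B_R$.

  At a point of $\partial^*F_i\cap\partial^*F_j$ both $F_i$ and $F_j$ have
  density $1/2$. An approximate limit of $T$ at such a point would belong to both
  $K_i$ and $K_j$, which is impossible. By Theorem~\ref{thm:BV}, $\H^1$-almost
  every such point is a jump point. By the same density argument one of $T^+,T^-$
  lies in $K_i$ and the other in $K_j$, so $|T^+-T^-|\ge1$. The matrix
  $(T^+-T^-)\otimes\nu$ is symmetric and positive semidefinite, so $T^+-T^-$ is a
  positive multiple of $\nu$ and the trace of the matrix is $|T^+-T^-|$. Thus
  $\Delta u(\Sigma)\ge\H^1(\Sigma)$, and \eqref{eq:jump} follows from
  \eqref{eq:perimeter}.

  \emph{Step 3:} conclusion. If $\varphi\in C_c^\infty(B_R)$ is radial and
  nonincreasing, with $0\le\varphi\le1$, then
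  \[
    \int\varphi\,d\Delta u=-\int T\cdot\nabla\varphi
    \le\lambda R\int|\nabla\varphi|\le2\pi\lambda R^2.
  \]
  Hence $\Delta u(B_R)\le2\pi\lambda R^2$. The set $\Sigma$ has zero area, and
  the trace of $\nabla^2u$ is at least $2\sqrt{\det\nabla^2u}$. So \eqref{eq:MA}
  and \eqref{eq:jump} give
  \[
    2\pi\lambda R^2\ge\Delta u(\Sigma)+2\int_{B_R}\sqrt{\det\nabla^2u}
    \ge p(\bb)+2\sqrt{k_0b_0}+2\sum_{i=1}^N\sqrt{k_ib_i}.
  \]
  Finally
  \[
    2\sqrt{k_0b_0}=2\sqrt{(\lambda^2\pi R^2-w)(\pi R^2-V)}
    =2\pi\lambda R^2-\frac w\lambda-\lambda V+o(1),
  \]
  and we obtain \eqref{eq:transport} by letting $R\to\infty$.
\end{proof}

\section{From stationary clusters to packings}\label{sec:packing}

The next lemma is a form of Moukarzel's reciprocal figure~\cite{Mo}, and
\eqref{eq:pressure} is the pressure formula of \cite{CHH}. We include the short
proof.

\begin{lemma}[reciprocal figure]\label{lem:reciprocal}
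  Let $\E$ be a stationary cluster with $\boldsymbol m(\E)=\ba$. One can assign a
  point $z_C\in\RR^2$ to each face $C$, with $z_C=0$ for the unbounded face, so
  that the maps $\xi_C(x)=z_C-p_Cx$ have the following property. If an edge
  separates the faces $C$ and $D$, and $\nu$ is its unit normal pointing from $C$
  to $D$, then
  \begin{equation}\label{eq:reciprocal}
    \xi_D(x)-\xi_C(x)=\nu(x)\qquad\text{at every point $x$ of the edge.}
  \end{equation}
  Moreover
  \begin{equation}\label{eq:pressure}
    P(\E)=2\sum_{i=1}^Np_ia_i,
  \end{equation}
  and in particular $\pmax>0$.
\end{lemma}

\begin{proof}
  Consider an edge $\sigma$, crossed from $C$ to $D$. By the third condition in
  Definition~\ref{def:stationary}, the vector
  \[
    z_\sigma=\nu(x)-(p_C-p_D)x
  \]
  does not depend on $x\in\sigma$. It changes sign if $\sigma$ is crossed in the
  opposite direction. Along a small loop around a vertex the three normals at the
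  vertex add up to zero, and so do the three pressure differences. Hence the
  three vectors $z_\sigma$ add up to zero. In other words, the edges, oriented by
  their normals and taken with coefficients $z_\sigma$, form a $1$-cycle. A cycle
  in the plane has zero intersection number with every closed path. So the sum of
  the $z_\sigma$ over the crossings of a closed path, transversal to the edges and
  avoiding the vertices, is zero.

  We can therefore define $z_C$ as the sum of the $z_\sigma$ along any such path
  leading from the unbounded face to $C$. Then $z_D-z_C=z_\sigma$, which is
  \eqref{eq:reciprocal}.

  Now apply the divergence theorem to $\xi_C$ on each bounded face $C$ and add the
  results. Since $\xi_C=0$ for the unbounded face, \eqref{eq:reciprocal} shows
  that each edge contributes minus its length. As
  $\operatorname{div}\xi_C=-2p_C$, we obtain \eqref{eq:pressure}.
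\end{proof}

\begin{proposition}[the packing of a cluster]\label{prop:packing}
  Let $\E$ be a stationary cluster with $\boldsymbol m(\E)=\ba$, and let
  $\lambda>\pmax$. There is an $N$-packing with
  \[
    w=\lambda^2\sum_{i=1}^Na_i,\qquad k_i=(\lambda-p_i)^2a_i\quad(i=1,\dots,N).
  \]
\end{proposition}

\begin{proof}
  Let $\delta=\lambda-\pmax$. For each face $C$ put
  \[
    T_C(x)=\lambda x+\xi_C(x)=z_C+(\lambda-p_C)x,\qquad K_C=T_C(\overline C).
  \]
  Since $\pmax>0=p_0$, all the factors $\lambda-p_C$ are at least $\delta$. For
  $x\in\RR^2$ let $S(x)$ be the convex hull of the points $T_C(x)$ with
  $x\in\overline C$. Two different faces whose closures contain $x$ share an edge
  through $x$, so by \eqref{eq:reciprocal}
  \begin{equation}\label{eq:unit}
    |T_C(x)-T_D(x)|=1\qquad\text{if }C\ne D\text{ and }
    x\in\overline C\cap\overline D.
  \end{equation}
  Thus $S(x)$ is a point, a unit segment, or an equilateral triangle with unit
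  sides.

  \emph{Step 1:} we claim that the sets $S(x)$ are pairwise disjoint. Let
  $x\in C$ and $y\in D$ be such that the segment from $x$ to $y$ avoids the
  vertices and is transversal to the edges. As $x'=x+t(y-x)$ moves along the
  segment, consider $T_{C'}(x')\cdot(y-x)$, where $C'$ is the face containing
  $x'$. Inside a face its derivative in $t$ is at least $\delta|y-x|^2$. At an
  edge it jumps by $\nu\cdot(y-x)$, which is positive because $\nu$ points into
  the face being entered. Hence
  \[
    (T_D(y)-T_C(x))\cdot(y-x)\ge\delta|y-x|^2.
  \]
  Such pairs $(x,y)$ are dense in $\overline C\times\overline D$, so the
  inequality holds on all of $\overline C\times\overline D$. Taking convex
  combinations we get $(z'-z)\cdot(y-x)\ge\delta|y-x|^2$ for all $z\in S(x)$ and
  $z'\in S(y)$. The claim follows.

  \emph{Step 2:} suppose that $\dist(z,K_C)<1/2$ and that $T_C(x)$, with
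  $x\in\overline C$, is a point of $K_C$ nearest to $z$. We claim that
  $z\in S(x)$.

  Let $v=z-T_C(x)$. There is nothing to prove if $v=0$. Otherwise
  $x\in\partial C$. Since $T_C$ is a positive dilation followed by a translation,
  $v$ has nonpositive scalar product with every vector of the tangent cone of
  $\overline C$ at $x$.

  If $x$ is not a vertex, this cone is a half-plane. So $v=t\nu$, where $\nu$ is
  the outer normal of $C$ and $0<t<1/2$. By \eqref{eq:reciprocal}, $S(x)$ is the
  segment from $T_C(x)$ to $T_C(x)+\nu$, and it contains $z$.

  If $x$ is a vertex, the three sectors at $x$ belong to different regions, so the
  cone is a sector of 120 degrees. The outer normals $\nu_1,\nu_2$ of its sides
  form an angle of 60 degrees, and $v=s\nu_1+t\nu_2$ with $s,t\ge0$. From
  $\frac{\sqrt3}2(s+t)\le|v|<\frac12$ we get $s+t<1$. By \eqref{eq:reciprocal},
  $S(x)$ is the triangle with vertices $T_C(x)$, $T_C(x)+\nu_1$, $T_C(x)+\nu_2$,
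  and again it contains $z$.

  \emph{Step 3:} we claim that $\dist(K_C,K_D)\ge1$ if $C\ne D$. Otherwise some
  point $z$ has distance less than $1/2$ from both sets. Let $T_C(x)$ and $T_D(y)$
  be nearest points to $z$ in $K_C$ and $K_D$. By Step~2 we have
  $z\in S(x)\cap S(y)$, so $x=y$ by Step~1. But then $|T_C(x)-T_D(x)|<1$,
  against~\eqref{eq:unit}.

  \emph{Step 4:} conclusion. For $i=0,\dots,N$ let $K_i$ be the union of the sets
  $K_C$ over the faces $C$ of $E_i$. By Step~3 these sets have mutual distances at
  least $1$, and $m(K_i)=(\lambda-p_i)^2a_i$ for $i\ge1$. If $U$ is the unbounded
  face then $K_U=\lambda\overline U$, so $\RR^2\setminus K_0$ is bounded. The rest
  of $K_0$ consists of disjoint translates of the sets $\lambda\overline C$, with
  $C$ an empty chamber, and they do not meet $K_U$. Hence
  \[
    w=\lambda^2m(\RR^2\setminus U)-\lambda^2m(E_0\setminus U)
     =\lambda^2\sum_{i=1}^Na_i. \qedhere
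  \]
\end{proof}

\begin{theorem}[duality]\label{thm:duality}
  For every $\ba\in\RR_+^N$ formula \eqref{eq:intro} holds, the minimum being
  taken over all $N$-packings.
\end{theorem}

\begin{proof}
  Proposition~\ref{prop:transport}, with $\lambda^2=w/\sum_ia_i$, shows that every
  packing gives an upper bound for $p(\ba)$. Take $\E\in\M(\ba)$ and a packing
  given by Proposition~\ref{prop:packing}. For this packing the bound is
  $2\lambda\sum_ia_i-2\sum_i(\lambda-p_i)a_i$, which equals $P(\E)$
  by~\eqref{eq:pressure}.
\end{proof}

\section{Estimates on the least perimeter}\label{sec:estimates}

The packing of one cluster provides competitors for all other areas. The
resulting estimate depends on the cluster only through its areas and pressures.

\begin{theorem}[variation of the areas]\label{thm:variation}
  Let $\E$ be a stationary cluster with $\boldsymbol m(\E)=\ba$. For every
  $\bb\in[0,\infty)^N$,
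  \begin{equation}\label{eq:variation}
    p(\bb)\le P(\E)+\sum_{i=1}^Np_i(b_i-a_i)
    +\sum_{i=1}^N(\pmax-p_i)\big(\sqrt{b_i}-\sqrt{a_i}\big)^2.
  \end{equation}
\end{theorem}

\begin{proof}
  Apply Propositions~\ref{prop:packing} and~\ref{prop:transport} with the same
  $\lambda>\pmax$:
  \begin{align*}
    p(\bb)&\le\sum_{i=1}^N\Big(\lambda(a_i+b_i)-2(\lambda-p_i)\sqrt{a_ib_i}\Big)\\
    &=\sum_{i=1}^Np_i(a_i+b_i)
      +\sum_{i=1}^N(\lambda-p_i)\big(\sqrt{b_i}-\sqrt{a_i}\big)^2.
  \end{align*}
  Now let $\lambda\to\pmax$ and use \eqref{eq:pressure}.
\end{proof}

We need to know that \eqref{eq:variation} is strict when a region of highest
pressure is made to vanish. This follows from the next two lemmas.

\begin{lemma}\label{lem:lipschitz}
  The function $p$ is locally Lipschitz on $\RR_+^N$.
\end{lemma}

\begin{proof}
  Let $\E\in\M(\ba)$, let $p_h=\pmax$, and let $\ba'$ be obtained from $\ba$ by
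  replacing $a_h$ with $0$. By \eqref{eq:variation} we have
  $p(\ba')\le p(\ba)-\pmax a_h$. Adding a distant disk to a minimizer for $\ba'$
  gives $p(\ba)\le p(\ba')+2\sqrt{\pi a_h}$. Hence $\pmax\le2\sqrt{\pi/a_h}$.
  Moreover \eqref{eq:pressure} gives $p_ia_i\ge-\pmax\sum_ja_j$ for every $i$.

  So the pressures of the clusters in $\M(\ba)$ are uniformly bounded when $\ba$
  ranges in a compact set $Q\subseteq\RR_+^N$. Then \eqref{eq:variation} gives a
  constant $L$ such that $p(\bb)\le p(\ba)+L|\bb-\ba|$ for all $\ba,\bb\in Q$.
\end{proof}

\begin{lemma}[cost of a small region]\label{lem:small}
  For every $\bb\in\RR_+^N$,
  \[
    \lim_{\epsilon\to0^+}\frac{p(b_1,\dots,b_N,\epsilon)-p(\bb)}{\epsilon}=+\infty.
  \]
\end{lemma}

\begin{proof}
  Let $\F\in\M(b_1,\dots,b_N,\epsilon)$. By the isoperimetric inequality,
  $F_{N+1}$ shares a length of at least $2\sqrt{\pi\epsilon}/(N+1)$ with some
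  $F_j$, $0\le j\le N$. Give $F_{N+1}$ to $F_j$. This removes the common edges and
  leaves an $N$-cluster whose vector of areas is within $\epsilon$ of $\bb$. By
  Lemma~\ref{lem:lipschitz} there is a constant $L$ such that, for small
  $\epsilon$,
  \[
    p(\bb)-L\epsilon\le p(b_1,\dots,b_N,\epsilon)-\frac{2\sqrt{\pi\epsilon}}{N+1}.
    \qedhere
  \]
\end{proof}

\begin{proposition}[removal of a region of highest pressure]\label{prop:strict}
  In Theorem~\ref{thm:variation} suppose that $N\ge2$, $p_h=\pmax$, $b_h=0$, and
  $b_i>0$ for $i\ne h$. Then the inequality \eqref{eq:variation} is strict.
\end{proposition}

\begin{proof}
  Let $\Phi(\bb)$ be the right hand side of \eqref{eq:variation} and let $\be_h$
  be the $h$-th coordinate vector. Since $p_h=\pmax$, for $\epsilon>0$ we have
  \[
    p(\bb+\epsilon\be_h)\le\Phi(\bb+\epsilon\be_h)=\Phi(\bb)+\pmax\,\epsilon.
  \]
  If $p(\bb)=\Phi(\bb)$, this contradicts Lemma~\ref{lem:small}.
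\end{proof}

\section{Connectedness}\label{sec:connected}

Throughout this section $N\ge1$, $\ba\in\RR_+^N$ and
$\alpha=\min\{a_1,\dots,a_N\}$.

\begin{proposition}\label{prop:highest}
  Let $\E\in\M(\ba)$. Every region $E_h$ with $p_h=\pmax$ is connected.
\end{proposition}

\begin{proof}
  Suppose not. Split off a face $C$ of $E_h$ and let $D$ be the rest of $E_h$.
  Apply Proposition~\ref{prop:strict} to the resulting $(N+1)$-cluster,
  prescribing the area $0$ for $C$, the area $a_h$ for $D$, and the old areas for
  the other regions. The left hand side of \eqref{eq:variation} is $p(\ba)$. Since
  $C$ and $D$ both have pressure $\pmax$, both sums on the right hand side vanish.
  We obtain $p(\ba)<P(\E)$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:algebra}
  Let $0<c<a$ and $\beta\ge\alpha$. If
  \[
    \beta<\big(\sqrt\beta-\sqrt c\big)^2+\big(\sqrt a-\sqrt{a-c}\big)^2,
  \]
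  then $c>4\alpha a^2/(a+\alpha)^2$.
\end{lemma}

\begin{proof}
  Expanding the squares we find $\sqrt{a(a-c)}<a-\sqrt{\beta c}\le a-\sqrt{\alpha c}$.
  Squaring gives $2a\sqrt{\alpha c}<(a+\alpha)c$, which is the statement.
\end{proof}

\begin{theorem}[size and number of the components]\label{thm:components}
  Let $\E\in\M(\ba)$.
  \begin{enumerate}
  \item Suppose that $E_i$, with $i\ge1$, has $M_i\ge2$ faces. Then every face $C$
    of $E_i$ satisfies
    \[
      m(C)>\frac{4\alpha a_i^2}{(a_i+\alpha)^2},
      \qquad\text{and hence}\qquad
      M_i<\frac{(a_i+\alpha)^2}{4\alpha a_i}.
    \]
  \item Every empty chamber has area larger than $4\alpha$.
  \end{enumerate}
\end{theorem}

\begin{proof}
  Fix $h\ge1$ with $p_h=\pmax$.

  In the first case $p_i<\pmax$ by Proposition~\ref{prop:highest}, so $i\ne h$.
  Split off $C$, let $D$ be the rest of $E_i$, and put $c=m(C)$. We let $E_h$
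  vanish, let $C$ take its role, and let $D$ take the role of $E_i$. That is, we
  apply Proposition~\ref{prop:strict} to the $(N+1)$-cluster with the following
  areas, the others being unchanged:
  \[
    \begin{array}{l|ccc}
      \text{region} & E_h & C & D\\ \hline
      \text{pressure} & \pmax & p_i & p_i\\
      \text{old area} & a_h & c & a_i-c\\
      \text{new area} & 0 & a_h & a_i
    \end{array}
  \]
  The nonzero new areas are a permutation of $a_1,\dots,a_N$, so the left hand
  side of \eqref{eq:variation} is $p(\ba)=P(\E)$. The first sum on the right hand
  side is
  \[
    -\pmax a_h+p_i(a_h-c)+p_ic=-(\pmax-p_i)a_h.
  \]
  Therefore
  \[
    0<(\pmax-p_i)\Big(-a_h+\big(\sqrt{a_h}-\sqrt c\big)^2
      +\big(\sqrt{a_i}-\sqrt{a_i-c}\big)^2\Big).
  \]
  Lemma~\ref{lem:algebra} gives the bound on $m(C)$. Summing it over the faces of
  $E_i$ gives the bound on $M_i$.

  In the second case split off an empty chamber $C$, of area $c$. Prescribe the
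  area $0$ for $E_h$ and the area $a_h$ for $C$. Since $p_C=0$,
  Proposition~\ref{prop:strict} gives
  \[
    0<\pmax\Big(-a_h+\big(\sqrt{a_h}-\sqrt c\big)^2\Big),
  \]
  that is, $c>4a_h\ge4\alpha$.
\end{proof}

\begin{theorem}\label{thm:connected}
  Let $\E\in\M(\ba)$. Every region $E_i$ with $a_i\le(3+2\sqrt2)\alpha$ is
  connected. In particular, if
  \begin{equation}\label{eq:ratio}
    \max_i a_i\le(3+2\sqrt2)\min_i a_i,
  \end{equation}
  then $\E$ is connected. This applies to every $\E\in\M(1,\dots,1)$, for any
  number of regions.
\end{theorem}

\begin{proof}
  The roots of $r^2-6r+1$ are $3\pm2\sqrt2$. So $1\le a_i/\alpha\le3+2\sqrt2$
  implies
  \begin{equation}\label{eq:two}
    \frac{(a_i+\alpha)^2}{4\alpha a_i}\le2.
  \end{equation}
  If $E_i$ had $M_i\ge2$ faces, Theorem~\ref{thm:components} would give $M_i<2$.
\end{proof}

As in \cite{PT}, connectedness of a cluster refers to the regions
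$E_1,\dots,E_N$. We have not excluded empty chambers of area larger than
$4\alpha$. For weak minimizers the conclusion includes the external region.

\begin{theorem}[weak case]\label{thm:weak}
  If \eqref{eq:ratio} holds and $\E\in\M^*(\ba)$, then all the regions
  $E_0,E_1,\dots,E_N$ are connected.
\end{theorem}

\begin{proof}
  The region $E_0$ is connected by Proposition~\ref{prop:weak}. Let
  $\ba^*=\boldsymbol m(\E)$. Then $\E\in\M(\ba^*)$ and $\min_ja_j^*\ge\alpha$, so
  the regions with $a_i^*=a_i$ are connected by Theorem~\ref{thm:connected}.

  Suppose that $a_i^*>a_i$ and that $E_i$ is disconnected. Let $p_h=\pmax>0$. By
  Proposition~\ref{prop:weak} we have $p_i=0$ and $a_h^*=a_h$. Split off a
  smallest face $C$ of $E_i$, let $D$ be the rest of $E_i$, and let $c\le d$ be
  their areas. Apply Proposition~\ref{prop:strict} with the new areas $0$ for
  $E_h$, $\max\{c,a_h\}$ for $C$, and $\max\{d,a_i\}$ for $D$. After relabeling,
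  these areas are admissible for the weak problem, so the left hand side of
  \eqref{eq:variation} is at least $P(\E)$. Dividing by $\pmax$ and writing
  $t_+=\max\{t,0\}$, we obtain
  \[
    a_h<\big(\sqrt{a_h}-\sqrt c\big)_+^2+\big(\sqrt{a_i}-\sqrt d\big)_+^2.
  \]
  The right hand side is nonincreasing in $c$ and in $d$. So we may replace $c$
  and $d$ with the smaller numbers $c'=ca_i/a_i^*$ and $da_i/a_i^*=a_i-c'$, and
  then drop the positive parts. Lemma~\ref{lem:algebra} and \eqref{eq:two} give
  $c'>a_i/2$, which contradicts $c\le d$.
\end{proof}

\end{document}
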